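\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}

\def\C{\mathbb{C}}
\def\Pbb{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\Acal{\mathcal{A}}
\def\Dcal{\mathcal{D}}
\def\Lcal{\mathcal{L}}
\def\Pcal{\mathcal{P}}
\def\Ucal{\mathcal{U}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Special endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call an endomorphism $f$ of $\mathbb{P}^k_{\mathbb C}$ of degree $d\geq2$ special if it multiplies some rational pluricanonical form by a constant. For every $k\geq 1$ we prove that the following conditions are equivalent.
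\begin{enumerate}
\item The map $f$ is special.
\item It is semiconjugate to an affine self-map of a torus bundle over an abelian variety.
\item Its multipliers generate a number field.
\end{enumerate}
Condition (3) can be weakened to one on the moduli of the Jacobians of the repelling cycles. In dimension greater than one, such a statement was known for regular polynomial skew products of $\mathbb{C}^2$. The main step is an extension to $\mathbb{P}^k$ of Zdunik's rigidity theorem.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Special rational maps and skew products}
The \emph{special} rational maps of $\Pbb^1$ are, up to conjugacy, the power maps, the $\pm$Chebyshev maps and the Latt\`es maps. Zdunik~\cite{Zdu90} showed that for no other map is $\log|f'|$ cohomologous to a constant with respect to the measure of maximal entropy. She later showed that every other map has a cycle whose characteristic exponent exceeds the Lyapunov exponent~\cite{Zdu14}.

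Special maps can also be recognized arithmetically. Settling a conjecture of Milnor~\cite{Mil06}, Ji--Xie~\cite{JX23} proved that a map whose multipliers are integers of an imaginary quadratic field is special. Huguin~\cite{Hug23} combined Zdunik's work with arithmetic equidistribution to allow multipliers in any number field, and Ji--Xie--Zhang~\cite{JXZ} only asked that a power of the modulus of each multiplier lie in that field.

The starting point of this paper is a two-dimensional version of Huguin's theorem. It concerns \emph{regular polynomial skew products}, the polynomial maps $(p(z),q(z,w))$ that extend to endomorphisms of $\Pbb^2$.

\begin{thm}[Y.~Zhang~\cite{ZhaY26}]\label{thm:skew}
For a regular polynomial skew product of degree $d\geq2$, the multipliers generate a number field if and only if the map is semiconjugate, in skew product form, to an affine self-map of a connected commutative algebraic group of dimension two. Up to conjugacy, these maps are the products of two special polynomials and the maps $(z^d,D_d(w,\zeta z^m))$, where $D_d$ is the Dickson polynomial, $\zeta^{d-1}=1$ and $m\in\{1,2\}$.
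\end{thm}

G.-R.~Zhang~\cite[Theorems A and B]{ZhaG26} recently weakened the arithmetic hypothesis, for rational maps and for regular polynomial skew products, essentially to condition (4) of Theorem~\ref{thm:main} below. Both results on skew products are obtained by applying a one-variable theorem to the base and to the periodic fibers. We treat all endomorphisms of $\Pbb^k$, where no invariant fibration is available.

\subsection{Special endomorphisms}
Throughout, $f$ is an endomorphism of $\Pbb^k=\Pbb^k_\C$ of algebraic degree $d\geq2$, with $k\geq1$. If $x$ has exact period $n$, its \emph{multipliers} are the eigenvalues of $Df^n(x)$, and we put
\[
\Jac(x)=\det Df^n(x),\qquad \chi(x)=\tfrac1n\log|\Jac(x)|.
\]

\begin{defi}
The map $f$ is \emph{special} if $f^*\omega=c\,\omega$ for some $c\in\C^*$ and some nonzero rational section $\omega$ of $K_{\Pbb^k}^{\otimes m}$, $m\geq1$. In an affine chart, this says that a nonzero rational function $h$ satisfies
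\[
(h\circ f)\cdot(\det Df)^m=c\,h.
\]
\end{defi}

For example, the Dickson maps above are special, with
\[
\omega=\frac{(dz\wedge dw)^{\otimes2}}{z^2(w^2-4\zeta z^m)}.
\]
By Theorem~\ref{thm:main} and the results just quoted, the definition agrees with the usual one when $k=1$ and with that of~\cite{ZhaY26} for skew products.

\subsection{Semiconjugacy}
In higher dimension the natural models are not only groups. The homogeneous lift to $\C^2$ of a Latt\`es map, for instance, is covered by a self-map of the complement of the zero section in a line bundle of nonzero degree over an elliptic curve.

\begin{defi}
A \emph{torus bundle} is a torsor $\pi:Y\to A$ under a torus $T=\mathbb G_m^r$ over an abelian variety $A$; either $T$ or $A$ may be trivial. A morphism $g:Y\to Y$ is \emph{affine} if there are an isogeny $g_T$ of $T$ and a surjective morphism $g_A:A\to A$ such that
\[
g(t\cdot y)=g_T(t)\cdot g(y),\qquad \pi\circ g=g_A\circ\pi.
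\]
We call $f$ \emph{semiconjugate} to $g$ if $f\circ\Pi=\Pi\circ g$ for a dominant, generically finite rational map $\Pi:Y\dashrightarrow\Pbb^k$.
\end{defi}

Torus bundles are the AT-varieties of Ji--Song--Xie~\cite{JSX26}, who use them to define exceptional maps, building on the work of Dinh--Sibony~\cite{DS02} on commuting endomorphisms.

\subsection{Main results}

\begin{thm}\label{thm:main}
For an endomorphism $f$ of $\Pbb^k$ of degree $d\geq2$, the following are equivalent.
\begin{enumerate}
\item The map $f$ is special.
\item It is semiconjugate to an affine self-map of a torus bundle.
\item Its multipliers generate a number field.
\item There are a finitely generated field $K\subset\C$, an integer $N$ and a hypersurface $Z$ such that, for each repelling periodic point $x\notin Z$, some positive integral power of $|\Jac(x)|$ has degree at most $N$ over $K$.
\end{enumerate}
When they hold, $f$ is postcritically finite and its multipliers are algebraic integers.
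\end{thm}

As in~\cite[Corollary 1.5]{ZhaG26}, one may take for $K$ the field generated by the exponentials of finitely many numbers $\chi(x)$. This extends a theorem of~\cite{JXZ} to every dimension.

\begin{cor}
If $f$ is not special, the numbers $\chi(x)$, for $x$ repelling, span an infinite-dimensional $\Q$-vector space.
\end{cor}

Theorem~\ref{thm:main} rests on an analytic statement. Let $\mu$ be the equilibrium measure of $f$ and $J$ its support. Using the Fubini--Study metric, put
\[
\varphi=\log\|\det Df\|,\qquad L=L(f)=\int\varphi\,d\mu,
\]
so that $L$ is the sum of the Lyapunov exponents. Write $e(f,D)$ for the ramification index of $f$ along a prime divisor $D$.

\begin{thm}\label{thm:zdunik}
The following are equivalent.
\begin{enumerate}
\item[(a)] The map $f$ is special.
\item[(b)] There is a measurable function $u$ with $\varphi-L=u\circ f-u$ $\mu$-almost everywhere.
\item[(c)] There are weights $\nu(D)\in\{1,2,\dots,\infty\}$ on the prime divisors of $\Pbb^k$, all but finitely many equal to $1$, such that $\nu(f(D))=e(f,D)\,\nu(D)$.
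\end{enumerate}
If $f$ is not special, then for some $\varepsilon>0$ the repelling periodic points in $J$ with $\chi>L+\varepsilon$ are Zariski dense, and so are those with $\chi<L-\varepsilon$.
\end{thm}

For $k=1$, condition (c) says that $f$ has a parabolic orbifold~\cite{Mil06}, and we recover the two results of Zdunik recalled above. For $k\geq2$, the closest result we know is the characterization of Latt\`es maps by the absolute continuity of $\mu$, due to Berteloot--Dupont~\cite{BeD05}.

The difficulty in (b)$\Rightarrow$(c) is that (b) controls only the \emph{modulus} of Jacobians, and only on $J$, which may lie in the zero set of a pluriharmonic function. In the ramification lemma (Lemma~\ref{lem:ram}) we complexify $J$ and continue the resulting identity analytically up to a branch divisor. Two ratios $\alpha_1,\alpha_2$ of ramification indices appear. They satisfy $\alpha_1+\alpha_2=2=\alpha_1^{-1}+\alpha_2^{-1}$, so both equal $1$.

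The passage from Theorem~\ref{thm:zdunik} to (4)$\Rightarrow$(1) follows Huguin's strategy. We borrow the use of the complex conjugate map from~\cite{JXZ} and the treatment of the bound $N$ from~\cite{ZhaG26}, and we reduce to number fields by perturbing finitely many inverse branches. The implications (1)$\Rightarrow$(2) and (1)$\Rightarrow$(3), and the integrality of the multipliers, use a theorem on log Calabi--Yau pairs from the preprint~\cite{MYY24} of Moraga--Y\'a\~nez--Yeong. Nothing else depends on that preprint.

\section{Inverse branches and ramification lemma}
The goal of this section is Lemma~\ref{lem:ram}. We use the following properties of $\mu$, for which see~\cite{DS10}: it is mixing, $f^*\mu=d^k\mu$, and quasi-plurisubharmonic functions are $\mu$-integrable. Thus $f^{-1}(J)=J$, $\varphi\in L^1(\mu)$, and local analytic subsets of positive codimension are $\mu$-null. Let $R_f$ be the ramification divisor and
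\[
\Pcal=\bigcup_{n\geq1}f^n(\Supp R_f)
\]
the postcritical set; no closure is taken. For a function $\psi$ we write $\psi_n=\sum_{i<n}\psi\circ f^i$. In particular $\varphi_n=\log\|\det Df^n\|$.

\subsection{Inverse branches}
Let $(\hat f,\hat\mu)$ be the natural extension of $(f,\mu)$, on the space of backward orbits $\hat x=(x_{-n})_{n\geq0}$. It is ergodic. Its conditional measure over $x\notin\Pcal$ is the measure $\mathbf P_x$ for which $x_{-n}$ is uniformly distributed in $f^{-n}(x)$.

\begin{thm}[Briend--Duval, Dinh--Sibony]\label{thm:branches}\leavevmode
\begin{enumerate}
\item \textup{(\cite{BD01}, \cite[\S1.4]{DS10})} Let $x\notin\Pcal$. The uniform measure on $f^{-n}(x)$ converges to $\mu$. For each $\varepsilon>0$ there is a neighborhood of $x$ on which, for all large $n$, the map $f^n$ has at least $(1-\varepsilon)d^{kn}$ inverse branches with images of diameter $O(d^{-n/2})$.
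\item \textup{(\cite{BD99})} There is $\theta<1$ such that, for $\hat\mu$-almost every $\hat x$, the inverse branches of $f^n$ sending $x_0$ to $x_{-n}$ are defined on a common neighborhood of $x_0$ and have Lipschitz constants $O(\theta^n)$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:ball}
There are a point $b\in J\setminus\Pcal$, a ball $B$ centered at $b$ in an affine chart, constants $C>0$ and $\theta<1$, and a set $\Acal$ of backward orbits of $b$ with $\mathbf P_b(\Acal)>0$, such that:
\begin{enumerate}
\item each $a\in\Acal$ is equidistributed with respect to $\mu$;
\item the inverse branch $g_{a,n}$ of $f^n$ along $a\in\Acal$ is defined near $\overline B$, and both its Lipschitz constant and the oscillation of $\varphi\circ g_{a,n}$ on $\overline B$ are at most $C\theta^n$, for $n\geq1$;
\item the image of $\mu|_B\otimes\mathbf P_b|_\Acal$ under $(x,a)\mapsto(g_{a,n}(x))_n$ is at most $\hat\mu$.
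\end{enumerate}
\end{lem}

\begin{proof}
By Birkhoff's theorem, almost every $\hat x$ is equidistributed and satisfies $\varphi(x_{-n})=o(n)$. As $e^\varphi$ is Lipschitz, Theorem~\ref{thm:branches}(2) gives both estimates in (2), with a slightly larger $\theta$, and with $B$ and $C$ depending on $\hat x$. Choose a typical $b$, and then a set of positive $\mathbf P_b$-measure on which $B$ and $C$ are uniform. Finally, (3) holds because distinct inverse branches of $f^n$ on $B$ have disjoint images.
\end{proof}

We fix these data. A \emph{loop} of order $n$ is an inverse branch $\gamma$ of $f^n$, defined near $\overline B$, with $\gamma(\overline B)\subset B$ and $\|D\gamma\|<1$ on $\overline B$ in the chart. Its unique fixed point $p(\gamma)=\lim_i\gamma^i(b)$ is a repelling periodic point in $J$. Loops can be composed. By Lemma~\ref{lem:ball}, there is $n_0$ such that
\begin{equation}\label{eq:loop}
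g_{a,n}\text{ is a loop whenever }a\in\Acal,\ n\geq n_0\text{ and }g_{a,n}(B)\cap\tfrac12B\neq\emptyset.
\end{equation}

\begin{lem}\label{lem:loops}\leavevmode
\begin{enumerate}
\item For some $n$ there are distinct loops $\gamma_1,\dots,\gamma_q$ of order $n$ with $q>d^{(k-1)n}$.
\item Given such loops, a point $x\in B$ and a hypersurface $Z$, the proportion of compositions $w=\gamma_{i_1}\circ\dots\circ\gamma_{i_j}$ with $w(x)\in Z$ tends to $0$ as $j\to\infty$.
\item For any loops $w$ and $\gamma$, we have $p(w\circ\gamma^i)\to w(p(\gamma))$ and $\chi(p(w\circ\gamma^i))\to\chi(p(\gamma))$ as $i\to\infty$.
\end{enumerate}
Assertions (2) and (3) hold for loops of any endomorphism on any ball.
\end{lem}

\begin{proof}
(1) The Ces\`aro means of $\mathbf P_b\{a\in\Acal: g_{a,n}(b)\in\frac12B\}$ have lower limit at least $\mathbf P_b(\Acal)\mu(\frac12B)>0$. By~\eqref{eq:loop}, there is $c>0$ such that there are at least $cd^{kn}$ loops of order $n$ for infinitely many $n$.

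(2) The $q^j$ points $w(x)$ are distinct and lie in $f^{-nj}(x)$. Take a line through $x$ not contained in $f^{nj}(Z)$. Its preimage under $f^{nj}$ has degree at most $d^{(k-1)nj}$, so it meets $Z$ in at most $d^{(k-1)nj}\deg Z=o(q^j)$ points.

(3) The maps $\gamma^t$ converge to $p(\gamma)$ exponentially fast on $\overline B$, which gives the first claim. Let $n,n'$ be the orders of $\gamma,w$, and let $x=p(w\circ\gamma^i)$. Since $\varphi_n\circ\gamma$ and $\varphi_{n'}\circ w$ are smooth on $\overline B$,
\[
\varphi_{n'+ni}(x)=\varphi_{n'}(x)+\sum_{t=1}^i\varphi_n(\gamma^t(x))=i\,\varphi_n(p(\gamma))+O(1).\qedhere
\]
\end{proof}

\subsection{Lifting paths}
For $x\notin\Pcal$ set
\[
\Phi(x)=\sum_{n\geq1}d^{-kn}\sum_{y\in f^{-n}(x)}\|Df^n(y)^{-1}\|.
\]
This function is Lebesgue integrable, by the area argument of~\cite{BD01}. Indeed, if $\kappa$ is the Fubini--Study form of mass one, then
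\[
\sum_{y\in f^{-n}(x)}\|Df^n(y)^{-1}\|^2\,\kappa^k\leq k\,(f^n)_*\kappa\wedge\kappa^{k-1},
\]
and the right side has mass $kd^{(k-1)n}$. By Cauchy--Schwarz, the $n$-th term of $\Phi$ has $L^2$ norm at most $\sqrt k\,d^{-n/2}$.

Call a continuous path $\beta:[0,1]\to\Pbb^k$ \emph{tame} if it is smooth on $(0,1)$, if $\beta(t)\notin\Pcal$ for $t<1$, and if $\Phi\circ\beta$ is locally integrable on $(0,1)$. Such a path has one lift under $f^n$ starting at each point of $f^{-n}(\beta(0))$. Since $f^n$ is finite and open, the lifts extend continuously to $t=1$, and every point of $f^{-n}(\beta(1))$ is the endpoint of one of them. The lifts are tame, because $\Phi\leq C_n\,\Phi\circ f^n$ for a constant $C_n$.

\begin{lem}\label{lem:path}
Let $\beta$ be tame with $\beta(1)\notin\Pcal$, and let $\delta>0$. The proportion of lifts of $\beta$ under $f^n$ of diameter greater than $\delta$ tends to $0$.
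\end{lem}

\begin{proof}
Fix $\varepsilon>0$ and apply Theorem~\ref{thm:branches}(1) at both endpoints. We get $\eta>0$ such that all but a proportion $2\varepsilon$ of the lifts have diameter $O(d^{-n/2})$ on $[0,\eta]$ and on $[1-\eta,1]$. Let $\ell_n$ be the mean length of the lifts on $[\eta,1-\eta]$. Then $\sum_n\ell_n\leq\int_\eta^{1-\eta}\Phi(\beta)\|\beta'\|\,dt<\infty$, so $\ell_n\to0$.
\end{proof}

\subsection{Ramification lemma}
The map $f$ acts on the set of prime divisors, surjectively and with finite fibers. The \emph{backward orbit} of a prime divisor $D$ consists of the prime divisors $E$ with $f^n(E)=D$ for some $n\geq0$. Call $D$ \emph{postcritical} if $D\subset\Pcal$, and \emph{exceptional} if its whole backward orbit is postcritical.

\begin{lem}\label{lem:exc}
A backward orbit contains only finitely many postcritical divisors. There are finitely many exceptional divisors, and their union $H$ satisfies $f^{-1}(H)=H$.
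\end{lem}

\begin{proof}
The postcritical divisors form finitely many forward orbits. Each of them is finite or passes through $D$ at most once, which proves the first claim. If $D$ is exceptional, its backward orbit is therefore a finite set that contains its own preimage, so it equals its preimage and $f$ permutes it. In particular $D$ is periodic, and only finitely many postcritical divisors are periodic.
\end{proof}

Let $\Omega$ be a nowhere vanishing holomorphic $k$-form on an open set $O$. A \emph{symmetry} at $y\in O$ is a germ of holomorphic map $\sigma:(O,y)\to O$ with $f^n\circ\sigma=f^m$, for some $m,n\geq0$ such that $f^m$ is a local biholomorphism at $y$. Symmetries are invertible, and they preserve $J$ and the $\mu$-null sets. Define $j_\sigma$ by $\sigma^*\Omega=j_\sigma\Omega$.

\begin{lem}\label{lem:ram}
Suppose that $O$ meets $J$ and that, for every symmetry $\sigma$ at a point $y\in J\cap O$, the function $|j_\sigma|$ is constant on $J$ near $y$. If $E,E'$ are prime divisors that are not postcritical and $f^m(E)=f^{m'}(E')$, then
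\[
e(f^m,E)=e(f^{m'},E').
\]
\end{lem}

\begin{proof}
We may shrink $O$ as long as it meets $J$. Since $\mu(H)=0$, we assume $O\cap H=\emptyset$.

\smallskip\noindent
\textbf{Step 1. We complexify $J$.}
Let $O^c$ be $O$ with the opposite complex structure, and let $\widetilde J=\{(x,x):x\in J\cap O\}\subset O\times O^c$. Among all points of $\widetilde J$, and all germs of complex submanifolds containing the germ of $\widetilde J$ at that point, choose one of least dimension. After shrinking $O$, it is represented by a closed submanifold $M\subset O\times O^c$ of pure dimension containing $\widetilde J$. It has the following uniqueness property.
\begin{itemize}
\item[(U)] A germ of holomorphic function on $M$ at a point of $\widetilde J$ that vanishes on $\widetilde J$ is zero.
\end{itemize}
Indeed, by minimality its differential vanishes at all nearby points of $\widetilde J$, and by induction so do all its derivatives.

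Let $\pi_1,\pi_2$ be the projections of $M$. By (U), there is a point of $\widetilde J$ near which both have constant rank. The image under $\pi_i$ of a small neighborhood of this point is a submanifold of positive $\mu$-measure, so both ranks are $k$. Shrinking $O$ again, we assume that $\pi_1$ and $\pi_2$ are submersions. Let $M_0$ be a component of $M$ meeting $\widetilde J$.

\smallskip\noindent
\textbf{Step 2. We construct two paths and lift them into $O$.}
Let $\Dcal$ be the countable set of prime divisors in the grand orbits of $E$ and of the components of $R_f$, and let $|\Dcal|$ be their union. Let $\Sigma$ be the grand orbit of their singular loci and pairwise intersections. It is a countable union of subvarieties of codimension at least two. A point outside $\Sigma$ that lies on a non-postcritical member of $\Dcal$ is not in $\Pcal$.

The open set $\pi_1(M_0)$ meets $J$. By Theorem~\ref{thm:branches}(1), it meets a component of $f^{-i}(E)$ for some $i$. Replacing $E$ by this component and $m$ by $m+i$ does not change $e(f^m,E)$, so we assume that it meets $E$. As the projections are submersions, we can choose
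\[
(y_1,y_2)\in M_0\quad\text{with}\quad y_1\in E,\quad y_1,y_2\notin\Sigma.
\]
Choose also $(y_0,y_0)\in M_0\cap\widetilde J$ with $y_0\notin|\Dcal|$.

There is a path $c=(c_1,c_2)$ in $M_0$ from $(y_0,y_0)$ to $(y_1,y_2)$ such that both paths $\beta_i=f^m\circ c_i$ are tame. To see this, take a smooth finite-dimensional family of paths $c^s$ with these endpoints such that $s\mapsto c^s(t)$ is a submersion for each $t\in(0,1)$. For almost every $s$, the set $c^s((0,1))$ misses the sets $\pi_i^{-1}(|\Dcal|)$, which are countable unions of complex hypersurfaces. Moreover $\Phi\circ f^m\circ\pi_i$ is locally integrable where $f^m\circ\pi_i$ is a submersion. By Fubini's theorem, almost every $c^s$ is suitable.

We now lift $\beta_1$ and $\beta_2$ in three stages, always from a common starting point. First lift under $f^{m'}$ so that the first path ends on $E'$. Its endpoint is then outside $\Pcal$, and this remains true for all further lifts. The endpoint of the second path is outside $\Sigma\cup H$, so it has an iterated preimage outside $\Pcal$. Lift again so that the second path ends at such a preimage. Now Lemma~\ref{lem:path} applies to both paths, while the preimages of their common starting point equidistribute towards $\mu$. Hence some further pair of lifts is contained in $O$.

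We have obtained $n\geq m'$ and paths $\tilde\beta_1,\tilde\beta_2$ in $O$, with the same starting point, such that $f^n\circ\tilde\beta_i=f^m\circ c_i$. Put $z_i=\tilde\beta_i(1)$. The local degree of $f^n$ at $z_1$ is $e(f^{m'},E')$, and that of $f^m$ at $y_1$ is $e(f^m,E)$.

\smallskip\noindent
\textbf{Step 3. We continue analytically along $c$.}
For $t<1$, let $\sigma_{i,t}$ be the symmetry at $c_i(t)$ with value $\tilde\beta_i(t)$ and $f^n\circ\sigma_{i,t}=f^m$. Then $G_t=\sigma_{1,t}\times\sigma_{2,t}$ is a germ of biholomorphism of $O\times O^c$. We claim that, on the germ of $M$ at $c(t)$,
\begin{equation}\label{eq:cont}
G_t(M)\subset M\qquad\text{and}\qquad j_{\sigma_{1,t}}(x_1)\,\overline{j_{\sigma_{2,t}}(x_2)}\ \text{ is constant}.
\end{equation}
For $t=0$ the two symmetries coincide. Thus $G_0$ preserves $\widetilde J$, and the holomorphic function in~\eqref{eq:cont} is constant on $\widetilde J$ by hypothesis. So the claim for $t=0$ follows from (U). For $t$ near any $t_0<1$, the $G_t$ are germs of a single holomorphic map. Since $M$ is a closed submanifold, the identity theorem shows that the set of $t$ satisfying~\eqref{eq:cont} is open and closed in $[0,1)$. This proves the claim. Note that $(z_1,z_2)\in M$ as $M$ is closed, and that $G_t^{-1}$ has the same two properties as $M$ has pure dimension.

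\smallskip\noindent
\textbf{Step 4. We compare exponents.}
The point $\beta_i(1)$ is not in $\Sigma$. Near it, the critical values of $f^m$ and $f^n$ therefore lie in one smooth hypersurface. By the local form of branched coverings, there are coordinates $(\tau_i,\xi_i)\in\C\times\C^{k-1}$ centered at $y_i$, and coordinates centered at $z_i$ and at $\beta_i(1)$, in which $f^m$ and $f^n$ raise the first coordinate to a power and keep the others. For $t$ near $1$, the symmetry $\sigma_{i,t}$ is thus a branch of
\[
(\tau_i,\xi_i)\longmapsto(\tau_i^{\alpha_i},\xi_i),\qquad\text{where }\alpha_i>0\text{ and }\alpha_1=\frac{e(f^m,E)}{e(f^{m'},E')}.
\]
Let $V$ be a small connected neighborhood of $(y_1,y_2)$ in $M$. The set $V^*=V\setminus\{\tau_1\tau_2=0\}$ is connected, and~\eqref{eq:cont} continues along every path in it. Hence
\[
|\tau_1|^{\alpha_1-1}|\tau_2|^{\alpha_2-1}
\]
is bounded away from $0$ and $\infty$ on $V^*$. The functions $\tau_1$ and $\overline{\tau_2}$ are holomorphic submersions on $V$. Restricting to a disc through $(y_1,y_2)$ on which both vanish to order one, we find $\alpha_1+\alpha_2=2$.

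The same argument, applied to $G_t^{-1}$ near $(z_1,z_2)$, gives $\alpha_1^{-1}+\alpha_2^{-1}=2$. Hence $\alpha_1\alpha_2=1$, and $\alpha_1=\alpha_2=1$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:zdunik}}
\subsection{A Jacobian cohomologous to a constant implies special}
We begin with the equivalences in Theorem~\ref{thm:zdunik}.

\begin{proof}[Proof of \textup{(c)}$\Rightarrow$\textup{(a)}$\Rightarrow$\textup{(b)}]
Given $\nu$, set $\Delta=\sum_D(1-1/\nu(D))D$. The relation in (c) becomes
\begin{equation}\label{eq:Delta}
f^*\Delta=\Delta+R_f.
\end{equation}
Since $\deg R_f=(k+1)(d-1)$, we get $\deg\Delta=k+1$. For a suitable $m$ there is thus a rational $m$-canonical form $\omega$ with divisor $-m\Delta$. By~\eqref{eq:Delta}, $f^*\omega$ has the same divisor, which proves (a).

If $f^*\omega=c\,\omega$, then $m\varphi=\log|c|+\log\|\omega\|-\log\|\omega\|\circ f$. Integrating gives $\log|c|=mL$, and (b) follows.
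\end{proof}

\begin{proof}[Proof of \textup{(b)}$\Rightarrow$\textup{(c)}]
As in~\cite{Zdu90}, we first regularize $u$ and then read off the weights from ramification indices.

\smallskip\noindent
\textbf{Step 1. We verify the hypothesis of Lemma~\ref{lem:ram} on $B$.}
This is a standard argument of Liv\v{s}ic type. By Lemma~\ref{lem:ball}(2), for $a\in\Acal$ the functions $\varphi_n\circ g_{a,n}-\varphi_n(g_{a,n}(b))$ converge uniformly on $B$, say to $v_a$. By Lemma~\ref{lem:ball}(3), almost every $(x,x',a)\in B\times B\times\Acal$ satisfies
\[
u(x)-u(x')=\bigl[\varphi_n(g_{a,n}x)-\varphi_n(g_{a,n}x')\bigr]+\bigl[u(g_{a,n}x)-u(g_{a,n}x')\bigr].
\]
The laws of $g_{a,n}x$ and $g_{a,n}x'$ are dominated by $\mu$, and the distance between these points tends to $0$ uniformly. By Lusin's theorem, the second bracket tends to $0$ in measure. Fixing typical $a$ and $x'$, we see that $u$ agrees $\mu$-almost everywhere on $B$ with $v=v_a+\mathrm{const}$.

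Write $\|dz_1\wedge\dots\wedge dz_k\|=e^{-\rho}$ on $B$. Compute $\varphi_n\circ g_{a,n}=-\log\|\det Dg_{a,n}\|$ using, in the target, a chart from a fixed finite atlas. It is the sum of $\rho$, a pluriharmonic function, and a function whose oscillation tends to $0$. Thus $v-\rho$ is pluriharmonic, and $v=-\log\|\Omega\|$ for a nowhere vanishing holomorphic $k$-form $\Omega$ on $B$.

If $\sigma$ is a symmetry with $f^n\circ\sigma=f^m$, then $\mu$-almost everywhere
\[
\log|j_\sigma|=\varphi_m-\varphi_n\circ\sigma-u\circ\sigma+u=(m-n)L.
\]
By continuity $|j_\sigma|$ is constant on $J$.

\smallskip\noindent
\textbf{Step 2. We define the weights.}
Put $\nu(D)=\infty$ if $D$ is exceptional. Otherwise choose a non-postcritical $E$ with $f^m(E)=D$, and put $\nu(D)=e(f^m,E)$. This is well defined by Lemma~\ref{lem:ram}. The relation $\nu(f(D))=e(f,D)\nu(D)$ follows from the chain rule and Lemma~\ref{lem:exc}.

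Let $D_1,\dots,D_q$ be distinct prime divisors of weight at least $2$, and let $F$ be the sum of the finitely many postcritical divisors in their backward orbits. A component $E$ of $f^{-n}(D_i)$ that is not in $F$ has index $e=e(f^n,E)=\nu(D_i)\geq2$, so $e-1\geq e/2$. Therefore
\[
R_{f^n}\geq\tfrac12(f^n)^*(D_1+\dots+D_q)-\tfrac12F.
\]
Taking degrees gives $2(k+1)(d^n-1)\geq qd^n-\deg F$ for all $n$. Hence $q\leq2(k+1)$.
\end{proof}

Under (c), every postcritical divisor has weight at least $2$. So special maps are postcritically finite.

\begin{prop}\label{prop:loop}
If $f$ is not special, there are loops $\gamma_-$ and $\gamma_+$ with $\chi(p(\gamma_-))<L<\chi(p(\gamma_+))$.
\end{prop}

\begin{proof}
Otherwise one of the functions $\psi=\pm(\varphi-L)$ satisfies $\psi_n(p(\gamma))\leq0$ for every loop $\gamma$, where $n$ is the order of $\gamma$. We deduce (b) by the usual construction of a subaction. Put
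\[
\hat u(\hat x)=\sup\bigl\{\psi_n(x_{-n}):n\geq1,\ x_{-n}\in\tfrac12B\bigr\}.
\]
Almost everywhere, $\hat u>-\infty$ and $\hat u\circ\hat f\geq\hat u+\psi(x_0)$. Suppose $x_{-n}=g_{a,n}(x_0)$ for all $n$, with $x_0\in B$ and $a\in\Acal$. If $n\geq n_0$ and $x_{-n}\in\frac12B$, then $g_{a,n}$ is a loop by~\eqref{eq:loop}. Comparing with its fixed point gives $\psi_n(x_{-n})\leq C/(1-\theta)$. So $\hat u$ is finite on a set of positive measure, hence almost everywhere by ergodicity.

The Birkhoff averages of the nonnegative function $\hat u\circ\hat f-\hat u-\psi$ are $(\hat u\circ\hat f^n-\hat u-\psi_n)/n$, which tend to $0$ in measure. So this function vanishes, and $\hat u=\hat u\circ\hat f^n-\psi_n(x_0)$ for all $n$.

For large $n$, approximate $\hat u$ in measure by a function $v$ of $x_{-n}$ alone. Then $v\circ\hat f^n-\psi_n$ is an equally good approximation, and it depends only on $x_0$. Thus $\hat u$ depends only on $x_0$. This gives (b), so $f$ is special, a contradiction.
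\end{proof}

Given a hypersurface $Z$, Lemma~\ref{lem:loops} provides a loop $w$ with $w(p(\gamma_\pm))\notin Z$. For large $i$, the point $p(w\circ\gamma_\pm^i)$ is outside $Z$ and its exponent is as close to $\chi(p(\gamma_\pm))$ as we wish. This completes the proof of Theorem~\ref{thm:zdunik}.

\subsection{Proof of (1)$\iff$(4)}
If $f^*\omega=c\,\omega$ and $x$ is a point of exact period $n$ outside the divisor of $\omega$, then $\Jac(x)^m=c^n$. So (1) implies (4), with $K=\Q(|c|)$ and $N=1$.

For the converse, call a sequence in $\Pbb^k(\Qbar)$ \emph{generic} if each hypersurface over $\Qbar$ contains only finitely many of its terms. Yuan's theorem~\cite{Yua08} says that if $f$ is defined over a number field $K_0\subset\C$, then the $\Gal(\Qbar/K_0)$-orbits of a generic sequence of periodic points equidistribute towards $\mu$. The next lemma adapts~\cite[Proposition 3.1]{ZhaG26}.

\begin{lem}\label{lem:galois}
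Let $f$ be defined over a number field $K_0$, let $(x_j)$ be a generic sequence of periodic points, and let $\varepsilon>0$. The Haar measure of $\{\tau\in\Gal(\Qbar/K_0):\chi(\tau x_j)\geq L+\varepsilon\}$ tends to $0$.
\end{lem}

\begin{proof}
Let $\mu_j$ be the uniform measure on the cycle of $x_j$. We claim that $\mu_j(Z)\to0$ for each proper irreducible subvariety $Z$ over $\Qbar$. If not, take a counterexample of least dimension, and a subsequence with $\mu_j(Z)\geq\delta>0$. Then $\mu_j(f^i(Z))\geq\delta$ for all $i$, while the mass of the intersection of two distinct $f^i(Z)$ tends to $0$. So there are finitely many $f^i(Z)$. Their union is forward invariant and meets the cycle of $x_j$, so it contains $x_j$. This contradicts genericity.

Let $\xi$ be a continuous function and $\delta>0$. By Yuan's theorem, the periodic points whose Galois average of $\xi$ differs from $\int\xi\,d\mu$ by more than $\delta$ lie in a hypersurface. By the claim, the Galois averages of the measures $\mu_j$ therefore converge to $\mu$.

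The function $\xi_n=\max(\varphi_n/n-L,0)$ is continuous, and its mean over a cycle is at least $\max(\chi-L,0)$. Hence
\[
\limsup_j\int\max(\chi(\tau x_j)-L,0)\,d\tau\leq\int\xi_n\,d\mu.
\]
The right side tends to $0$ as $n\to\infty$, by the $L^1$ ergodic theorem.
\end{proof}

Now assume (4), and suppose that $f$ is not special.

\smallskip\noindent
\textbf{Step 1. We spread out.}
Let $f'$ be the complex conjugate of $f$, and enlarge $K$ so that both maps are defined over it. Choose a smooth affine $\Q$-variety $S$ with function field $K$ over which they extend to families $f_s,f'_s$ of endomorphisms of degree $d$. The inclusion $K\subset\C$ gives a point $s_0\in S(\C)$ with $f_{s_0}=f$ and $f'_{s_0}=f'$.

Let $\gamma_0=\gamma_+$, and let $\gamma_1,\dots,\gamma_q$ be as in Lemma~\ref{lem:loops}(1). Being a loop is an open condition. So these loops deform holomorphically to loops of $f_s$, and their conjugates to loops of $f'_s$, for $s$ in a connected neighborhood $\Ucal$ of $s_0$ in $S(\C)$. A word $w$ in the letters $0,\dots,q$ then defines loops of $f_s$ and $f_s'$, of some order $n$, with fixed points $p_w(s)$ and $p'_w(s)$. Put
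\[
\Lambda_w(s)=\det Df_s^n(p_w(s))\cdot\det D(f'_s)^n(p'_w(s)).
\]
The number $\Lambda_w(s_0)$ is a power of $|\Jac(p_w(s_0))|$. If $p_w(s_0)\notin Z$, then some power $\Lambda_w(s_0)^r$, $r\geq1$, has a minimal polynomial $Q$ over $K$ of degree at most $N$.

The fiber product $F$ over $S$ of the fixed point schemes of the two $n$-th iterates is finite over $S$. The product of the two determinants is a regular function $\Lambda$ on $F$. As $S$ is normal, the coefficients of $Q$ are regular on $S$. The point $(s_0,p_w(s_0),p'_w(s_0))$ lies over the generic point of $S$, and $F\to S$ is \'etale there because the fixed points are repelling. So $Q(\Lambda^r)$ vanishes on a Zariski neighborhood of that point. By the identity theorem, $Q(\Lambda_w^r)=0$ on all of $\Ucal$. Thus
\begin{equation}\label{eq:degree}
[\Q(s)(\Lambda_w(s)^r):\Q(s)]\leq N\qquad\text{for every }s\in\Ucal.
\end{equation}

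\smallskip\noindent
\textbf{Step 2. We specialize.}
The function $L$ is continuous in holomorphic families~\cite{BB07}, and $S(\Qbar)$ is dense in $S(\C)$. So we can fix $s\in\Ucal\cap S(\Qbar)$ and $\varepsilon>0$ with
\[
\chi(p_0(s))>L(f_s)+\varepsilon,\qquad \chi(p'_0(s))>L(f'_s)+\varepsilon.
\]
List the hypersurfaces over $\Qbar$ as $Z_1,Z_2,\dots$. Apply Lemma~\ref{lem:loops}(2) and (3) to the three maps $f$, $f_s$, $f'_s$ at once. For each $j$ we get a word $w_j$, ending with many zeros, such that $p_{w_j}(s_0)\notin Z$, and such that the points $x_j=p_{w_j}(s)$ and $x'_j=p'_{w_j}(s)$ avoid $Z_1\cup\dots\cup Z_j$ and satisfy
\[
\chi(x_j)>L(f_s)+\varepsilon,\qquad \chi(x'_j)>L(f'_s)+\varepsilon.
\]
Both sequences are generic. By~\eqref{eq:degree}, a power of $\Lambda_{w_j}(s)$ is fixed by a subgroup of $\Gal(\Qbar/\Q(s))$ of measure at least $1/N$. For $\tau$ in this subgroup we have $|\tau\Lambda_{w_j}(s)|=|\Lambda_{w_j}(s)|$, so
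\[
\chi(\tau x_j)+\chi(\tau x'_j)=\chi(x_j)+\chi(x'_j)>L(f_s)+L(f'_s)+2\varepsilon.
\]
This contradicts Lemma~\ref{lem:galois}, applied to $f_s$ and $f'_s$. Hence $f$ is special.

\subsection{Proof of (1)$\iff$(2)}
Assume (2). The product of invariant forms of top degree on $A$ and along the fibers is a nowhere vanishing $k$-form on $Y$, which $g$ multiplies by a constant $c\neq0$. Let $x$ be a point of exact period $n$ outside a suitable hypersurface. Its fiber in the domain of definition of $\Pi$ is finite and nonempty, and $\Pi$ is \'etale along it. Since $g$ is \'etale and $\Pi\circ g^n=f^n\circ\Pi$, the map $g^n$ sends this fiber into itself. At a point of the fiber fixed by $g^{nj}$ we find $\Jac(x)^j=c^{nj}$. So (4) holds, and $f$ is special.

For the converse we use the terminology of~\cite{KM98}. An endomorphism $g$ of a projective variety is \emph{polarized} if $g^*D\sim\delta D$ for an ample divisor $D$ and some $\delta>1$. We need the following results.

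\begin{thm}\label{thm:cited}\leavevmode
\begin{enumerate}
\item \textup{(Broustet--H\"oring~\cite{BH14})} Let $g$ be a polarized endomorphism of a normal projective variety $X$, and let $D$ be a reduced divisor with $g^{-1}(D)=D$ and $K_X+D$ $\Q$-Cartier. Then $(X,D)$ is log canonical.
\item \textup{(Moraga--Y\'a\~nez--Yeong~\cite[Theorem 1.4]{MYY24})} Let $(\Pbb^k,\Delta)$ be a log canonical pair with $\Delta\geq0$ and $K_{\Pbb^k}+\Delta\sim_\Q0$, satisfying~\eqref{eq:Delta}. There are surjective morphisms of normal projective varieties
\[
A_0\longleftarrow X''\longrightarrow X'\longrightarrow\Pbb^k
\]
with the following properties. The map $X'\to\Pbb^k$ is birational and extracts only log canonical places, $X''\to X'$ is finite, and $A_0$ is abelian. The pullback of $K_{\Pbb^k}+\Delta$ is $K_{X''}+\Delta''$ with $\Delta''$ effective and reduced. A general fiber of $X''\to A_0$ is a toric variety on which $\Delta''$ cuts out the complement of the torus. The base or the fiber may be a point.
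\item \textup{(Kawamata~\cite{Kaw81})} The quasi-Albanese map of a smooth variety of logarithmic Kodaira dimension zero is dominant, with irreducible general fibers.
\item \textup{(Meng--Zhang~\cite{MZ18})} If a dominant rational map of projective varieties semiconjugates a polarized endomorphism of the source to a surjective endomorphism of the target, the latter is polarized.
\end{enumerate}
\end{thm}

Part (2) describes the pair, and it remains to bring in the map $f$.

\begin{prop}\label{prop:bundle}
A special map is semiconjugate to an affine self-map $g$ of a torus bundle such that the linear part of $g_A$ is expanding. In particular, all backward orbits of the iterates of $g_A$ are dense in $A$.
\end{prop}

\begin{proof}
Let $\nu$ be as in Theorem~\ref{thm:zdunik}(c), with the associated divisor $\Delta$ and form $\omega=h\,(dz_1\wedge\dots\wedge dz_k)^{\otimes m}$.

\smallskip\noindent
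\textbf{Step 1. We lift $f$ to finite covers.}
Call a finite extension of $\C(\Pbb^k)$ \emph{admissible} if its ramification indices over each prime divisor $D$ of finite weight divide $\nu(D)$. By Abhyankar's lemma and the relation in (c), admissibility is preserved by composita and by base change along $f$. Since $\pi_1(\Pbb^k\setminus\Supp\Delta)$ is finitely generated, there are finitely many admissible extensions of degree at most a given bound. Their compositum $\Lcal$ is admissible, and any extension of $f^*$ to the algebraic closure maps $\Lcal$ into itself. So $f$ lifts to a polarized endomorphism $g$ of the normalization $\overline W$ of $\Pbb^k$ in $\Lcal$. (A similar lifting is used in~\cite{MYY24}.)

The extension generated by $h^{1/m}$ has index exactly $\nu(D)$ over each $D$ of finite weight. Take the bound so large that $\Lcal$ contains it. Then $K_{\Pbb^k}+\Delta$ pulls back to $K_{\overline W}+\Delta_W$, where $\Delta_W$ is the reduced preimage of the divisors of infinite weight. By Theorem~\ref{thm:cited}(1), the pair $(\overline W,\Delta_W)$ is log canonical. Hence so is $(\Pbb^k,\Delta)$, by~\cite[Proposition 5.20]{KM98}, and Theorem~\ref{thm:cited}(2) applies.

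\smallskip\noindent
\textbf{Step 2. We find an invariant fibration by tori.}
Let $U$ be the open set where $(\Pbb^k,\Delta)$ is klt, that is, where $|\omega|^{2/m}$ is locally integrable. Then $f^{-1}(U)=U$. The exceptional locus of $X'\to\Pbb^k$ is a divisor, made of log canonical places. So the preimage $W_0$ of $U$ in $X''$ is finite over $U$ and is the klt locus of $(X'',\Delta'')$. A general fiber of $W_0\to A_0$ is therefore a torus, contained in the smooth locus of $W_0$.

Since $\Delta''$ is effective and reduced, the indices of $X''$ over a divisor $D$ of finite weight equal $\nu(D)$. We may thus enlarge $\Lcal$ to contain $\C(X'')$. Let $W\subset\overline W$ be the preimage of $U$. Then $g:W\to W$ is finite, and $W\to W_0$ is finite and \'etale in codimension one. By purity of the branch locus, a general fiber of $W\to A_0$ is an \'etale cover of a torus, hence a disjoint union of tori.

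The pair $(\overline W,\Delta_W)$ is log canonical, $K_{\overline W}+\Delta_W\sim_\Q0$, and $\Delta_W$ is the divisorial part of $\overline W\setminus W_{\rm reg}$. So $W_{\rm reg}$ has logarithmic Kodaira dimension zero. Let $\pi:W_{\rm reg}\to A$ be the quasi-Albanese map followed by the projection to the abelian quotient. By Theorem~\ref{thm:cited}(3), it is dominant with irreducible general fibers. It contracts tori, and the map to $A_0$ factors through it. Hence $A\to A_0$ is finite, $\pi$ extends to the normal variety $W$, and its general fibers are tori.

By functoriality, $g$ induces a surjective morphism $g_A$ of $A$. It is polarized by Theorem~\ref{thm:cited}(4), so its linear part is an expanding similarity.

\smallskip\noindent
\textbf{Step 3. We show that the fibration is a bundle.}
Let $T$ be the torus of dimension $r=k-\dim A$. Let $A^\circ$ be the open set of points having an \'etale neighborhood $V$ with $W\times_AV\simeq V\times T$ over $V$. A very general fiber of $\pi$ is a torus, so the geometric generic fiber is one too, and $A^\circ\neq\emptyset$.

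Take a connected such neighborhood $V$ of $a\in A^\circ$. Through $g_A$, it is also an \'etale neighborhood of $g_A(a)$; let $W'$ be the corresponding pullback of $W$, a normal irreducible variety. Then $g$ induces a finite surjective $V$-morphism $V\times T\to W'$. On the geometric generic fiber this is a finite morphism between tori, hence the quotient by a finite subgroup $T_0\subset T$. By normality, $W'\simeq V\times(T/T_0)$. Thus $g_A(A^\circ)\subset A^\circ$. Since backward orbits are dense, $A^\circ=A$.

The bundle $W\to A$ has structure group $T\rtimes\mathrm{GL}_r(\Z)$. Its monodromy in $\mathrm{GL}_r(\Z)$ is finite, because it becomes trivial on a finite cover of a Zariski open set. After pulling back by multiplication by a suitable integer on $A$, we obtain a $T$-torsor $Y$, finite over $U$. The map $g_A$ lifts through this multiplication with the same linear part, so $g$ lifts to $Y$. On each fiber $g$ is an isogeny followed by a translation, and the isogeny is locally constant. So $g$ is affine.
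\end{proof}

\subsection{Proof of (1)$\iff$(3)}
If the multipliers lie in a number field, then the numbers $|\Jac(x)|^2$ lie in the compositum of this field and its complex conjugate. So (3) implies (4), hence (1).

Conversely, let $f$ be special, and take $Y$, $g$ and $\Pi$ from Proposition~\ref{prop:bundle}. Some periodic points lie outside the image of $Y$, so we first compactify.

\smallskip\noindent
\textbf{Step 1. We extend $\Pi$ to a toric bundle.}
On the generic fiber of $\pi$, write $\Pi=[s_0:\dots:s_k]$ with coprime Laurent polynomials $s_i$ over $\C(A)$. Let $Q$ be the convex hull of all their exponents. It has nonempty interior, since $\Pi$ is generically finite. Let $F$ be a homogeneous lift of $f$. By the Nullstellensatz, every valuation $v$ trivial on $\C$ satisfies
\[
\min_iv(F_i(s))=d\min_iv(s_i).
\]
So the $F_i(s)$ are coprime, and their polytope is $dQ$. The $s_i\circ g$ are coprime as well, because $g$ is finite. These two families are proportional, so they differ by a monomial. Hence $g_T^*Q$ is a translate of $dQ$. The linear map $d^{-1}g_T^*$ then preserves the polytope $Q-Q$, and so has finite order $l$. In other words, $g_T^l(t)=t^{d^l}$.

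Choose a smooth projective toric variety whose fan refines the normal fan of $Q$, and let $\overline Y\to A$ be the associated bundle. It is stratified by the subbundles attached to the $T$-orbits. The map $G=g^l$ extends to a finite endomorphism of $\overline Y$, with $G^{-1}(S)=S$ for every stratum $S$.

Let $I\subset\overline Y$ be the indeterminacy locus of $\Pi$. Since $G$ and $f$ are finite, $G^{-1}(I)=I$. So $I$ is invariant under the kernels of all iterates of $g_T$, hence under $T$. By density of backward orbits in $A$, it is a union of strata. If it were nonempty, it would contain a closed stratum. But after division by the monomial of the corresponding vertex of $Q$, all the $s_i$ are regular at the generic point of that stratum and one of them is a unit. Therefore $\Pi:\overline Y\to\Pbb^k$ is a surjective morphism.

\smallskip\noindent
\textbf{Step 2. We compute the multipliers.}
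Let $x$ have exact period $n$, and let $\lambda\neq0$ be one of its multipliers. Take a stratum $S$ of least dimension meeting $\Pi^{-1}(x)$. The set $S\cap\Pi^{-1}(x)$ is compact and is mapped into itself by $G^n$. Its number of connected components is bounded by an integer $N_0$ independent of $x$, since these sets are fibers of finitely many algebraic maps. So some component $V$ satisfies $G^{nj}(V)\subset V$, with $1\leq j\leq N_0$.

Let $\mathfrak m$ be the maximal ideal at $x$. Let $\mathfrak a_i$ be the ideal of germs $u$ such that $u\circ\Pi$ vanishes to order at least $i$ at every point of $V$. These ideals are stable under pullback by $f^{lnj}$, and $\mathfrak a_1=\mathfrak m$. If $u\in\mathfrak a_i\setminus\mathfrak m^2$ with $i\geq 1$, then $u$ is part of a coordinate system, so $\det D\Pi$ vanishes to order at least $i-1$ on $V$. Hence $\mathfrak a_i\subset\mathfrak m^2$ for large $i$, and $\lambda^{lj}$ is an eigenvalue on some quotient $\mathfrak a_i/\mathfrak a_{i+1}$. Taking the Taylor term of order $i$ embeds this quotient equivariantly in
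\[
H^0\bigl(V,\operatorname{Sym}^i\Omega^1_{\overline Y}|_V\bigr),
\]
where $V$ has its reduced structure.

The bundle $\Omega^1_{\overline Y}|_S$ has a $G$-invariant filtration with three quotients. The first is the conormal bundle of $S$, on which $G^*$ vanishes. The other two are the trivial bundles $\pi^*\Omega^1_A$ and $\Omega^1_{S/A}$, on which $G^*$ acts through the linear part of $g_A^l$ and through the scalar $d^l$. Sections of a trivial bundle over $V$ are constant, as $V$ is compact, connected and reduced. It follows that $\lambda^{lj}=\beta^{lnj}$, where $\beta$ is a monomial, with nonnegative exponents, in $d$ and the eigenvalues of the linear part of $g_A$.

Thus $\lambda=\zeta\beta^n$ with $\zeta^{lj}=1$. The eigenvalues of an endomorphism of $A$ are algebraic integers. So $\lambda$ is an integer of the number field generated by these eigenvalues and the $(l\cdot N_0!)$-th roots of unity. This field does not depend on $x$, and Theorem~\ref{thm:main} is proved.

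\end{document}
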